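\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsthm,amssymb,amsfonts,amsmath}
\usepackage{thm-restate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\title{Tverberg transversals beyond prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
By the center transversal theorem, any $k+1$ point sets in $\R^d$ admit a $k$-flat that lies deep in all of them.
Tverberg and Vre\'cica conjectured in 1993 that this depth can be certified by partitions: if $m=d-k$ and the $i$'th set has $(m+1)r_i-m$ points, then it can be split into $r_i$ parts in such a way that a single $k$-flat meets the convex hulls of all parts of all sets.
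For $m=2$ they proved this for sets of $(m+1)r_i$ points.
For $m\geq 3$ and $k\geq 1$, earlier results need all the $r_i$ to be powers of one prime.

We show that $(m+1)r_i$ points suffice in every codimension, as soon as the $r_i$ exceed a constant that depends only on $m$.
Thus a large set of $n$ points is split into $\lfloor n/(m+1)\rfloor$ parts.
This is optimal if $m+1$ divides $n$, and within one part of optimal otherwise.
The same holds for point sets that are continuously assigned to linear subspaces, and for complex flats.
All of these results follow from a Tverberg-type theorem for sections of vector bundles, whose proof uses no group action.
\end{abstract}

\section{Introduction}

The Ham-Sandwich theorem and the Centerpoint theorem are the two extreme cases of one result, due to Dol'nikov and to \v{Z}ivaljevi\'c and Vre\'cica.
For finite point sets it reads as follows.

\begin{theorem}[Center transversal theorem \cite{dolnikov,zv}]
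Let $P_0,\ldots,P_k$ be finite sets in $\R^d$, where $m:=d-k\geq 1$.
Then there is a $k$-flat such that every closed halfspace containing it contains at least $\lceil |P_i|/(m+1)\rceil$ points of each $P_i$.
\end{theorem}

For $k=0$, Tverberg's theorem \cite{tverberg} says much more: the set can be split into $\lceil |P_0|/(d+1)\rceil$ parts whose convex hulls share a point.
Let us call a flat an \emph{$r$-Tverberg transversal} of $P$ if $P$ can be partitioned into $r$ parts whose convex hulls all meet the flat.
Every halfspace containing such a flat contains at least $r$ points of $P$.
Tverberg and Vre\'cica \cite{tv} proposed a common generalization of the two theorems:

\begin{conjecture}
\label{Conj:tv}
Let $P_0,\ldots,P_k$ be sets in $\R^{k+m}$ with $|P_i|=(m+1)r_i-m$.
Then there is a $k$-flat that is an $r_i$-Tverberg transversal of $P_i$ for every $i$.
\end{conjecture}

They proved this for $m=1$, and for $m=2$ they proved the slightly weaker form in which $|P_i|=(m+1)r_i$.
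The case $m=2$ is special because of Birch's theorem \cite{birch}: every centerpoint of $3r$ points in the plane lies in $r$ vertex-disjoint triangles.
Already in $\R^3$, a centerpoint need not be a Tverberg point \cite{avis}.

Later progress came from equivariant topology.
Extending results of \v{Z}ivaljevi\'c \cite{zivaljevic} and Vre\'cica \cite{vrecica}, Karasev \cite{karasev} proved Conjecture \ref{Conj:tv} when all the $r_i$ are powers of the same prime $p$ and $pm$ is even.
Colorful \cite{bmz} and complex \cite{ss} versions are known under similar conditions, and such conditions are inherent in the equivariant method \cite{ozaydin}.
For arbitrary $r_i$, one can round each of them up to a power of two, which may nearly double the number of points.
Even if all $r_i$ are equal and $m$ is even, the excess caused by rounding is unbounded, since the gaps between prime powers are.

In this work we prove the weaker form of Conjecture \ref{Conj:tv} in every codimension, for all large $r_i$ and without any arithmetic condition.

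\begin{theorem}
\label{Thm:main}
For every $m\geq 1$ there is a number $R(m)$ with the following property.
Let $k\geq 0$ and let $P_0,\ldots,P_k$ be sets in $\R^{k+m}$ with $|P_i|=(m+1)r_i$, where $r_i\geq R(m)$.
Then there is a $k$-flat that is an $r_i$-Tverberg transversal of $P_i$ for every $i$.
\end{theorem}

Additional points can be put into arbitrary parts, so for large sets of any sizes we get $\lfloor |P_i|/(m+1)\rfloor$ parts.
More than $\lceil |P_i|/(m+1)\rceil$ parts are impossible in general.
To see this, take affinely independent points $p_0,\ldots,p_k$ and place a small $m$-simplex around each $p_i$, orthogonal to the flat that these points span.
Let $P_i$ consist of $m+1$ tiny clusters, of sizes as equal as possible, at the vertices of the $i$'th simplex.
Any $k$-flat meeting all the sets $\conv P_i$ lies, for each $i$, in a closed halfspace that meets at most one cluster of $P_i$.
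So the number of parts in Theorem \ref{Thm:main} is optimal, and for other sizes we lose at most one part.

Since parts can be merged, $(m+1)\max\{r_i,R(m)\}$ points always suffice.
In particular, we get a statement for all parameters:

\begin{corollary}
Conjecture \ref{Conj:tv} holds for all $k$ and all $r_0,\ldots,r_k$ if every set has $C(m)$ additional points, where $C(m)$ depends only on $m$.
\end{corollary}

We will prove Theorem \ref{Thm:main} in a more general setting.
Schnider \cite{schnider} considered masses that are continuously assigned to the $l$-dimensional linear subspaces of $\R^d$.
He showed that for any $k+1+d-l$ such assignments, some subspace contains a $k$-flat that is a center transversal of all of them.
Define a \emph{point assignment} $P$ of size $n$ on the Grassmann manifold $G_l(\R^d)$ as a list of $n$ continuous maps $p_j\colon G_l(\R^d)\to\R^d$ with $p_j(h)\in h$.
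We write $P^h$ for the list $p_1(h),\ldots,p_n(h)$, in which points may coincide.
With the same number of assignments, we obtain Tverberg transversals:

\begin{restatable}{theorem}{subspacethm}
\label{Thm:subspaces}
Let $0\leq k<l\leq d$ and $m=l-k$.
Let $P_0,\ldots,P_{k+d-l}$ be point assignments on $G_l(\R^d)$, where $P_i$ has size $(m+1)r_i$ and $r_i\geq R(m)$.
Then there are a subspace $h\in G_l(\R^d)$ and a $k$-flat in $h$ that is an $r_i$-Tverberg transversal of $P_i^h$ for every $i$.
\end{restatable}

Theorem \ref{Thm:main} is the case $l=d$.
The result behind it concerns vector bundles.
Following \cite{hell}, a \emph{Birch partition} of $(m+1)r$ vectors in an $m$-dimensional vector space is a partition into $r$ parts, each of which has the origin in its convex hull.
A bundle with nonzero top Stiefel-Whitney class forces a single section to have a zero (see \cite{milnor}).
We show that it forces many sections to have a Birch partition.

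\begin{restatable}{theorem}{bundlethm}
\label{Thm:bundles}
Let $\xi_0,\ldots,\xi_s$ be real vector bundles of positive ranks $m_0,\ldots,m_s$ over a finite simplicial complex $Y$, and assume that $w_{m_0}(\xi_0)\cdots w_{m_s}(\xi_s)\neq 0$.
For each $i$, let $(m_i+1)r_i$ sections of $\xi_i$ be given, where $r_i\geq R(m_i)$.
Then there is a point of $Y$ at which, for every $i$, the values of the sections of $\xi_i$ have a Birch partition.
\end{restatable}

The idea of the proof is as follows.
A Birch partition is a perfect matching in the hypergraph of simplices that contain the origin.
If even a fractional perfect matching fails to exist, linear programming duality puts weights on the vectors, and the light vectors mostly lie in a halfspace.
Weights can be averaged, so this halfspace can be turned into a nowhere zero section.
The difficulty is the gap between fractional and integral matchings.
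We close it by using only simplices from a connected family of large complete multipartite subhypergraphs, for which rounding is possible without loss.
This viewpoint is inspired by the space and divisibility barriers of Keevash and Mycroft \cite{km}, and the skeleton-by-skeleton construction by Gromov's proof of his overlap theorem \cite{gromov}.

We construct the families in Section \ref{Sec:boxes} and carry out the rounding in Section \ref{Sec:weights}.
Theorem \ref{Thm:bundles} is proved in Section \ref{Sec:bundles}.
In Section \ref{Sec:application} we deduce Theorem \ref{Thm:subspaces} and a version for complex flats.

\section{Boxes in vector configurations}
\label{Sec:boxes}

Fix $m\geq 1$ and set $q:=m+1$ and $\alpha:=1/(2q^2)$.
A \emph{configuration} is a list $X=(x_1,\ldots,x_n)$ of vectors in $\R^m$.
We make no general position assumption.
All constants below may depend on $m$, but never on $n$ or $X$.

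A set $A\subseteq[n]$ is \emph{capturing} if $0\in\conv\{x_i\mid i\in A\}$, and $H(X)$ denotes the family of capturing sets.
A set $L\subseteq [n]$ is \emph{deep} if $L\setminus A$ is capturing whenever $|A|<\alpha n$.

A \emph{box} is a tuple $B=(B_0,\ldots,B_m)$ of nonempty subsets of $[n]$, called its \emph{sides}, such that $\{i_0,\ldots,i_m\}$ is capturing for every $(i_0,\ldots,i_m)\in B_0\times\cdots\times B_m$.
We call these tuples the \emph{members} of $B$.
The sides need not be disjoint.
Two boxes \emph{$\beta$-overlap} if their sides can be ordered so that $|B_j\cap B'_j|\geq\beta n$ for all $j$.
A \emph{$\beta$-family} is a family of at most $1/\beta$ boxes, all of whose sides have size at least $\beta n$.
A \emph{$\beta$-network} is a nonempty $\beta$-family whose $\beta$-overlap graph is connected.

A $\beta$-network is also a $\beta'$-network for every $0<\beta'\leq\beta$.
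Further, if $H(X)\subseteq H(X')$, then deep sets, boxes and networks for $X$ are also deep sets, boxes and networks for $X'$.

We begin with two standard facts about pivoting.

\begin{lemma}
\label{Lem:pivot}
\begin{enumerate}
\item[(a)] If $0\in\conv\{y_0,\ldots,y_m\}$ in $\R^m$ and $x\in\R^m$, then some $y_j$ can be replaced by $x$ so that the convex hull still contains $0$.
\item[(b)] In a configuration $(y_1,\ldots,y_{2q})$, any two capturing $q$-sets are joined by a sequence of capturing $q$-sets in which consecutive sets differ by the exchange of one element.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $x\neq 0$.
Let $p$ be the last point of $\conv\{y_0,\ldots,y_m\}$ on the ray from $0$ in direction $-x$.
As $p$ is not an interior point, it lies in the convex hull of $m$ of the $y_j$.
The origin lies between $p$ and $x$.

(b) Consider the polytope $\{\lambda\in\R^{2q}_{\geq 0}\mid\sum\lambda_a=1,\ \sum\lambda_ay_a=0\}$.
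It is defined by $q$ equations, so its vertices are supported on at most $q$ coordinates and its edges on at most $q+1$.
A set is capturing if and only if it contains the support of a vertex.
The $q$-sets containing the support of a fixed vertex are connected by exchanges.
The supports of two adjacent vertices lie in two $q$-subsets of a common $(q+1)$-set, and these are equal or differ by one exchange.
The claim follows because the graph of a polytope is connected.
\end{proof}

To find large boxes we use Matou\v{s}ek's partition theorem.
A hyperplane \emph{crosses} a set if it meets the set without containing it.

\begin{theorem}[Partition theorem \cite{matousek}]
\label{Thm:matousek}
Let $P$ be a set of $n$ points in $\R^m$ and let $2\leq s<n$ be an integer.
Then $P$ can be partitioned into classes of size at least $s$ and less than $2s$, and each class can be enclosed in a relatively open simplex (possibly unbounded or of lower dimension), such that every hyperplane crosses $O_m((n/s)^{1-1/m})$ of the simplices.
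\end{theorem}

Assume that $[n]$ is partitioned into \emph{cells}, and write $C(i)$ for the cell containing $i$.
We call a tuple $(i_1,\ldots,i_t)\in[n]^t$ \emph{stable for} $x\in\R^m$ if the family $H(x,x_{j_1},\ldots,x_{j_t})$ is the same for all $(j_1,\ldots,j_t)\in C(i_1)\times\cdots\times C(i_t)$.
The next lemma is a variant of the same-type lemma \cite{bv} and of the semi-algebraic regularity lemma \cite{fglnp}; see also \cite{bh}.
We include a proof, as we need one partition that works for all $x$ and for degenerate configurations.

\begin{lemma}
\label{Lem:stable}
For every $\varepsilon>0$ there is an $M$ such that for every configuration, $[n]$ has a partition into at most $M$ cells with the following property: for every $x\in\R^m$ and every $t\leq 2q$, all but at most $\varepsilon n^t$ tuples in $[n]^t$ are stable for $x$.
\end{lemma}

\begin{proof}
Multiplying vectors by positive scalars does not affect which sets are capturing, so we may assume that the nonzero vectors are distinct.
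Let $\eta>0$.
Put the zero vectors into one cell, enclosed in $\{0\}$.
Apply Theorem \ref{Thm:matousek} to the $n'$ remaining vectors with $s=\lceil n'/T\rceil$, where $T=T(m,\eta)$ is large; if $n'\leq 2T$, use singletons instead.
Then intersect all simplices with a large open cube.
This gives at most $T+1$ cells.
The vectors of the cell $C(i)$ lie in a relatively open polytope $\Delta_i$, depending only on the cell, which has at most $\nu=\nu(m)$ vertices.
For every affine function there are at most $\eta n$ indices $i$ such that its sign (in $\{+,0,-\}$) is not constant on $\Delta_i$.

Let $\varphi\colon(\R^m)^t\to\R$ be affine in each argument.
We claim that the sign of $\varphi$ is constant on $\Delta_{i_1}\times\cdots\times\Delta_{i_t}$ for all but $\eta_tn^t$ tuples, where $\eta_1=\eta$ and $\eta_t=\nu\eta_{t-1}+\eta$.
By induction, all but $\eta_tn^t$ tuples have the following two properties:
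\begin{enumerate}
\item[(1)] for every vertex $p$ of $\Delta_{i_t}$, the function $\varphi(\cdot,p)$ has constant sign on $\Delta_{i_1}\times\cdots\times\Delta_{i_{t-1}}$;
\item[(2)] the function $\varphi(x_{i_1},\ldots,x_{i_{t-1}},\cdot)$ has constant sign on $\Delta_{i_t}$.
\end{enumerate}
By (2), the signs in (1) do not include both $+$ and $-$.
Every point of $\Delta_{i_t}$ is a convex combination of all its vertices with positive coefficients, so the claim follows.

Now apply the claim to all square minors of the matrix with columns $x,y_1,\ldots,y_t$, viewed as functions of the $y_a$.
A set of columns is capturing if and only if it contains a minimal linearly dependent set whose dependency has coefficients of one sign.
By Cramer's rule, the signs of the minors determine whether this is the case.
The number of minors is bounded in terms of $m$, so it suffices to choose $\eta$ small enough.
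\end{proof}

Our first use of this lemma is a bounded list of boxes that attaches every vector to every deep set.

\begin{lemma}
\label{Lem:start}
There is a $\beta_0>0$ such that every configuration $X$ has a $\beta_0$-family $\cG(X)$ with the following property: for every deep set $L$ and every $i\in[n]$, there is a box $B\in\cG(X)$ with $i\in B_0$ and $B_j\cap L\neq\emptyset$ for $j=1,\ldots,m$.
\end{lemma}

\begin{proof}
Set $\delta:=(\alpha/q)^q$ and apply Lemma \ref{Lem:stable} with $\varepsilon=\delta/3$.
Call a set \emph{large} if it has at least $\delta n/(3qM)$ elements.
For each $m$-tuple $(B_1,\ldots,B_m)$ of large cells, let $B_0$ be the set of all $i$ for which $(\{i\},B_1,\ldots,B_m)$ is a box.
If $B_0$ is large, put $(B_0,\ldots,B_m)$ into $\cG(X)$.
This gives at most $M^m$ boxes with large sides.

Let $L$ be deep.
We count capturing tuples as in B\'ar\'any's proof of the first selection lemma \cite{barany}.
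By Carath\'eodory's theorem, we can greedily pick at least $\alpha n/q$ pairwise disjoint capturing subsets of $L$, each of size at most $q$.
The colorful Carath\'eodory theorem \cite{barany} says that from any list of $q$ capturing sets, repetitions allowed, we can choose one element each so that the chosen elements form a capturing set.
Different lists of our disjoint sets give different tuples, so $L^q$ contains at least $\delta n^q$ capturing tuples.

Let $i\in[n]$.
At most $\delta n^q/3$ tuples are not stable for $x_i$, and at most $\delta n^q/3$ have an entry in a cell that is not large.
Hence some capturing tuple $(i_0,\ldots,i_m)\in L^q$ is stable for $x_i$ and has only large cells.
By Lemma \ref{Lem:pivot}(a), after reordering, $\{i,i_1,\ldots,i_m\}$ is capturing.
Set $B_j:=C(i_j)$ for $j\geq 1$.
By stability, the corresponding set $B_0$ contains both $i$ and the large cell $C(i_0)$, so we have found the required box.
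\end{proof}

The second use is that large boxes can always be connected.

\begin{lemma}
\label{Lem:connect}
For every $\beta\in(0,1)$ there is a $\beta'\in(0,\beta]$ such that every nonempty $\beta$-family for a configuration $X$ is contained in a $\beta'$-network for $X$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{Lem:stable} with $\varepsilon=\beta^{2q}/3$ and set $\gamma:=\beta^{2q}/(6qM)$.
Let $(S_1,\ldots,S_q)$ and $(S_{q+1},\ldots,S_{2q})$ be two boxes of the family.
The product $S_1\times\cdots\times S_{2q}$ contains at least $3\varepsilon n^{2q}$ tuples $(i_1,\ldots,i_{2q})$.
At most $\varepsilon n^{2q}$ of them are not stable for $0$, and at most $2qM\gamma n^{2q}=\varepsilon n^{2q}$ of them have $|C(i_a)\cap S_a|<\gamma n$ for some $a$.
Fix one of the remaining tuples and set $C_a:=C(i_a)\cap S_a$.

Every capturing $q$-set $I\subseteq[2q]$ of $(x_{i_1},\ldots,x_{i_{2q}})$ gives a box $(C_a)_{a\in I}$.
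The boxes for $I=\{1,\ldots,q\}$ and $I=\{q+1,\ldots,2q\}$ each $\gamma$-overlap one of the two given boxes.
If a capturing set $I'$ arises from $I$ by exchanging $a$ for $a'$, then the sets $C_b$ with $b\in I\cap I'$, together with $C_a\cup C_{a'}$, form a box that $\gamma$-overlaps the boxes of both $I$ and $I'$.
By Lemma \ref{Lem:pivot}(b), the two given boxes are thus joined by a chain of at most $2^{2q+1}$ new boxes.
Join one box of the family to all the others in this way, and set $\beta':=\min\{\gamma,\beta/2^{2q+2}\}$.
\end{proof}

\section{Weights and Birch partitions}
\label{Sec:weights}

In this section we fix $\beta\in(0,1)$ and set $c:=\beta^2/(2q)$.
We write $\one_S\in\R^n$ for the indicator vector of $S\subseteq[n]$, and $\one:=\one_{[n]}$.
For a $\beta$-network $\cN$, define
\[ D_{\cN}:=cn\sum_{B\in\cN}\sum_{j=0}^m\frac{\one_{B_j}}{|B_j|}. \]
This is the load on the indices if each box of $\cN$ is used $cn$ times, spread uniformly over its members.
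All entries of $D_\cN$ lie between $0$ and $cq/\beta^2=1/2$.
We call $\omega\in\R^n$ a \emph{weighting for $\cN$} if
\begin{enumerate}
\item[(W1)] $\omega_{i_0}+\cdots+\omega_{i_m}\geq 0$ for every member $(i_0,\ldots,i_m)$ of a box of $\cN$, and
\item[(W2)] $\langle\omega,\one-D_\cN\rangle<0$.
\end{enumerate}
The weightings for $\cN$ form a convex set.
Two $\beta$-networks are \emph{close} if every box of either one $\beta$-overlaps some box of the other.
The following lemma is the heart of the proof.

\begin{lemma}
\label{Lem:rounding}
Let $X$ be a configuration of $n=qr\geq 2q^3/\beta^4$ vectors that has no Birch partition.
Let $\cN_1,\ldots,\cN_s$, where $s\leq q$, be pairwise close $\beta$-networks for $X$ whose union $\cB$ has at most $1/\beta$ boxes.
Then they have a common weighting.
\end{lemma}

\begin{proof}
Consider the convex cone generated by the vectors $e_{i_0}+\cdots+e_{i_m}\in\R^n$, where $(i_0,\ldots,i_m)$ runs through the members of the boxes of $\cB$.
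If this cone is disjoint from the convex hull of the points $\one-D_{\cN_a}$, then a separating linear functional is a common weighting.
So assume that the two sets intersect.
We will construct a Birch partition.

By assumption, $\one$ is the sum of an element of the cone and a convex combination of the $D_{\cN_a}$.
One of the networks, call it $\cN$, has coefficient at least $1/q$ in this combination.
Hence $\one$ is a nonnegative combination of members of boxes, in which every box of $\cN$ receives at least $cn/q$ times the uniform distribution on its members.
Let $y_B$ be the total coefficient of the members of $B$, and let $f_{B,j}(i)$ be the total coefficient of those whose $j$'th entry is $i$.
Then $f_{B,j}$ is supported on $B_j$, and
\[ \sum_i f_{B,j}(i)=y_B,\qquad \sum_{B,j}f_{B,j}(i)=1,\qquad \sum_B y_B=r. \]
Further, for $B\in\cN$ we have $y_B\geq cn/q$, and $f_{B,j}(i)\geq c/q$ for all $i\in B_j$.

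Fix a box $B^*\in\cN$.
Set $z_B:=\lceil y_B\rceil$ for $B\neq B^*$, and choose the integer $z_{B^*}$ so that $\sum_Bz_B=r$.
Then $z_{B^*}\geq cn/q-1/\beta\geq 0$.
Take $z_B$ copies of each box $B$.
These $r$ copies have $n$ sides in total, and a system of distinct representatives of these sides gives a Birch partition.
For $S\subseteq[n]$, let $a_S(B)$ be the number of sides of $B$ that are contained in $S$.
By Hall's theorem, it is enough to show that $\sum_Bz_Ba_S(B)\leq|S|$ for every $S$.
Since
\[ |S|=\sum_By_Ba_S(B)+\sum_{(B,j):\,B_j\not\subseteq S}\ \sum_{i\in S}f_{B,j}(i), \]
this is equivalent to
\begin{equation}
\label{Eq:hall}
\sum_{B\neq B^*}(z_B-y_B)\bigl(a_S(B)-a_S(B^*)\bigr)\ \leq\sum_{(B,j):\,B_j\not\subseteq S}\ \sum_{i\in S}f_{B,j}(i).
\end{equation}

Suppose first that some side $B_j$ of a box of $\cN$ has at least $\beta n$ elements in $S$ but is not contained in $S$.
Then the right hand side of \eqref{Eq:hall} is at least $c\beta n/q\geq q/\beta$, while the left hand side is at most $q/\beta$.

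Otherwise, every side of a box of $\cN$ that has at least $\beta n$ elements in $S$ is contained in $S$.
It follows that $a_S(B')\leq a_S(B)$ whenever $B\in\cN$ and $B'$ is any box that $\beta$-overlaps $B$.
As $\cN$ is connected, $a_S$ is constant on $\cN$.
As the networks are close, $a_S(B')\leq a_S(B^*)$ for all $B'\in\cB$.
We rounded all boxes other than $B^*$ upwards, so the left hand side of \eqref{Eq:hall} is at most $0$.

Thus \eqref{Eq:hall} always holds and $X$ has a Birch partition, which is a contradiction.
\end{proof}

Next, we extract geometric information from a weighting.
For $\omega\in\R^n$, let $\theta(\omega)$ be the $\lceil n/(2q)\rceil$'th smallest entry of $\omega$, and define the \emph{light set}
\[ L(\omega):=\{i\in[n]\mid\omega_i\leq\theta(\omega)\}. \]

\begin{lemma}
\label{Lem:light}
Let $\omega$ be a weighting for a $\beta$-network $\cN$ (of any configuration of $n$ vectors), and assume that $\cG(X)\subseteq\cN$.
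Then $L(\omega)$ is not deep for $X$.
\end{lemma}

\begin{proof}
Assume that it is deep, and write $\theta=\theta(\omega)$.
By Lemma \ref{Lem:start}, every $i\in[n]$ can be completed to a member of a box of $\cN$ using $m$ elements of $L(\omega)$.
So (W1) gives $\omega_i\geq-m\theta$ for all $i$.
Taking $i\in L(\omega)$, we see that $\theta\geq0$.
Fewer than $n/(2q)$ entries of $\omega$ are smaller than $\theta$, and all entries of $\one-D_\cN$ lie in $[1/2,1]$.
Therefore
\[ \langle\omega,\one-D_\cN\rangle\ \geq\ \Bigl(n-\frac{n}{2q}\Bigr)\frac{\theta}{2}-\frac{n}{2q}\,m\theta\ =\ \frac{n\theta}{4q}\ \geq\ 0, \]
which contradicts (W2).
\end{proof}

\section{Birch partitions in vector bundles}
\label{Sec:bundles}

Let $\xi$ be a vector bundle of rank $m$ over a finite simplicial complex $K$ of dimension at most $m$, and let $x_1,\ldots,x_n$ be sections of $\xi$, where $n=qr$.
Over each $b\in K$ they form a configuration $X(b)$, after identifying the fiber with $\R^m$ in any way.
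We write $H(b):=H(X(b))$.
Not being capturing is an open condition, so $H(b')\subseteq H(b)$ for all $b'$ sufficiently close to $b$.

We want to choose weightings continuously.
Lemma \ref{Lem:rounding} only applies to networks that are close, so we have to pass from one network to the next in small steps.
For this we borrow the classical way of contracting the space of subcontinua of a graph, which is to let them grow (see \cite{kelley}).

\begin{lemma}
\label{Lem:continuous}
There is a number $R(m)$ such that the following holds.
If $r\geq R(m)$ and no $X(b)$ has a Birch partition, then there is a continuous map $\omega\colon K\to\R^n$ such that for every $b\in K$ the set $L(\omega(b))$ is not deep for $X(b)$.
\end{lemma}

\begin{proof}
\emph{Step 1: nested configurations.}
We first subdivide $K$ and choose a point $b_\sigma\in K$ for every simplex $\sigma$, not necessarily inside $\sigma$, such that
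\begin{enumerate}
\item[(1)] $H(b_\tau)\subseteq H(b_\sigma)$ whenever $\tau$ is a face of $\sigma$;
\item[(2)] $H(b)\subseteq H(b_v)$ whenever $b$ lies in a simplex with vertex $v$.
\end{enumerate}
Fix a metric on $K$ and set $\lambda_m:=1$.
For $j=m,\ldots,0$, the sets
\[ O_j(b):=\{b'\in K\mid\dist(b,b')<\lambda_j\text{ and }H(b')\subseteq H(b)\},\qquad b\in K, \]
form an open cover of $K$.
Choose $\lambda_{j-1}\in(0,\lambda_j]$ such that every open ball of radius $2\lambda_{j-1}$ lies in one of them.
Subdivide $K$ so that all simplices have diameter less than $\lambda_{-1}$.
For a $j$-simplex $\sigma$ with barycenter $c_\sigma$, choose $b_\sigma$ such that $O_j(b_\sigma)$ contains the ball of radius $2\lambda_{j-1}$ around $c_\sigma$.
This gives (2).
If $\tau$ is a proper face of $\sigma$, then $\dist(b_\tau,c_\sigma)<\lambda_{j-1}+\lambda_{-1}\leq 2\lambda_{j-1}$, which gives (1).

\emph{Step 2: nested networks.}
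Let $K'$ be the subcomplex formed by the closed simplices that contain a point $b$ at which $[n]$ is deep, together with their faces.
If $v$ is a vertex of $K'$, then $[n]$ is deep at $b_v$ by (2), so $\cG(X(b_v))$ is nonempty.
Extend it to a network $\cN_v$ for $X(b_v)$ using Lemma \ref{Lem:connect}.
For a simplex $\sigma$ of $K'$ of positive dimension, the networks of its at most $q$ facets consist of boxes for $X(b_\sigma)$, by (1).
Use Lemma \ref{Lem:connect} to extend their union to a network $\cN_\sigma$ for $X(b_\sigma)$.

This process has at most $m+1$ rounds.
Hence there is a $\beta\in(0,1)$, depending only on $m$, such that all the $\cN_\sigma$ are $\beta$-networks.
We use this $\beta$ from now on, and we set $R(m):=\lceil 2q^2/\beta^4\rceil$.

\emph{Step 3: slowly varying networks.}
Let $\Gamma_\sigma$ be the $\beta$-overlap graph of $\cN_\sigma$, without loops, viewed as a metric space in which every edge is a segment of length $1$.
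If $\tau$ is a face of $\sigma$, then $\Gamma_\tau\subseteq\Gamma_\sigma$, and this inclusion does not increase distances.
We assign to each $b\in K'$ a compact path-connected set $Z(b)$ such that for every simplex $\sigma$ of $K'$,
\begin{enumerate}
\item[(3)] for each $b\in\sigma$ there is a vertex $v$ of $\sigma$ with $\Gamma_v\subseteq Z(b)\subseteq\Gamma_\sigma$;
\item[(4)] $Z$ is continuous on $\sigma$ with respect to the Hausdorff distance in $\Gamma_\sigma$.
\end{enumerate}
For a vertex $v$, set $Z(v):=\Gamma_v$.
Assume that $Z$ is defined on $\partial\sigma$.
For $b=(1-t)b'+tc_\sigma$, where $b'\in\partial\sigma$ and $t\in[0,1]$, let $Z(b)$ be the closed $(t/\beta)$-neighborhood of $Z(b')$ in $\Gamma_\sigma$.
The graph $\Gamma_\sigma$ is connected and has at most $1/\beta$ vertices, so for $t=1$ we get all of $\Gamma_\sigma$, independently of $b'$.
In a metric graph, closed neighborhoods depend continuously on the set and on the radius.
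Thus (3) and (4) hold.

Let $\cN(b)$ be the set of boxes that lie in $Z(b)$, as vertices of the graph.
An arc between two vertices of a graph is an edge path, so for $b\in\sigma$ the family $\cN(b)\subseteq\cN_\sigma$ is a $\beta$-network for $X(b_\sigma)$.
We claim that if $b,b'\in\sigma$ and the Hausdorff distance of $Z(b)$ and $Z(b')$ in $\Gamma_\sigma$ is less than $1$, then $\cN(b)$ and $\cN(b')$ are close.
Indeed, if $B\in\cN(b')$, then $Z(b)$ contains $B$ or an interior point of an edge at $B$.
In the second case it also contains an endpoint of this edge, since it is path-connected and contains a vertex.
In both cases, $B$ $\beta$-overlaps a box of $\cN(b)$.

\emph{Step 4: the weights.}
By (4) and uniform continuity, $K'$ has a subdivision $K''$ such that for every simplex $\rho$ of $K''$, the networks $\cN(u)$ at the vertices $u$ of $\rho$ are pairwise close.
There are at most $q$ of them, and if $\rho\subseteq\sigma$, they are all contained in $\cN_\sigma$.
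As $X(b_\sigma)$ has no Birch partition, Lemma \ref{Lem:rounding} gives them a common weighting $\omega_\rho$.
Define $\omega$ to be $\omega_\rho$ at the barycenter of $\rho$ and extend it linearly over the barycentric subdivision of $K''$.
Then extend it continuously to $K$ in any way.

If $b\notin K'$, then no set is deep for $X(b)$.
So let $b\in K'$.
Then $\omega(b)$ is a convex combination of $\omega_{\rho_0},\ldots,\omega_{\rho_j}$ for some chain $\rho_0\subset\cdots\subset\rho_j$ with $b\in\rho_j$.
Let $\sigma$ be a simplex of $K'$ containing $\rho_j$, and let $u$ be a vertex of $\rho_0$.
Each $\omega_{\rho_a}$ is a weighting for $\cN(u)$, and hence so is $\omega(b)$.
By (3), $\cN(u)$ contains $\cG(X(b_v))$ for some vertex $v$ of $\sigma$.
By Lemma \ref{Lem:light}, the set $L(\omega(b))$ is not deep for $X(b_v)$, and by (2) it is not deep for $X(b)$ either.
\end{proof}

\begin{lemma}
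\label{Lem:section}
If $r\geq R(m)$ and no $X(b)$ has a Birch partition, then $\xi$ has a nowhere zero section.
\end{lemma}

\begin{proof}
Take $\omega$ from Lemma \ref{Lem:continuous} and fix a Euclidean metric on $\xi$.
Call a vector $u$ in the fiber over $b$ \emph{good} if there is a threshold $\theta\in\R$ such that
\[ |\{i\mid\omega_i(b)<\theta\}|\geq\frac{n}{2q}\qquad\text{and}\qquad|\{i\mid\omega_i(b)\leq\theta,\ \langle u,x_i(b)\rangle\leq 0\}|<\alpha n. \]
For fixed $\theta$ both conditions are open, so the good vectors form an open subset of the total space.

Every fiber contains a good vector.
Indeed, after removing fewer than $\alpha n$ elements from $L(\omega(b))$, the rest is not capturing, so some $u$ has positive inner product with all the remaining vectors.
This $u$ is good, with a threshold slightly larger than $\theta(\omega(b))$.

We claim that $0$ is not a convex combination of good vectors in one fiber.
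By Carath\'eodory's theorem, it suffices to consider $q$ good vectors $u_0,\ldots,u_m$.
Let $\theta$ be the smallest of their thresholds.
At least $n/(2q)=q\alpha n$ indices $i$ have $\omega_i(b)<\theta$, and for each $j$, fewer than $\alpha n$ of these have $\langle u_j,x_i(b)\rangle\leq0$.
So some $x_i(b)$ has positive inner product with all the $u_j$, which proves the claim.

Near every point of $K$ there is a local section consisting of good vectors.
Combining these with a partition of unity gives a nowhere zero section.
\end{proof}

The main result of this section now follows from the usual covering argument for cup products.

\bundlethm*

\begin{proof}
Let $U_i\subseteq Y$ be the open set of points at which the sections of $\xi_i$ have no Birch partition, and assume that these sets cover $Y$.
After subdividing, $Y$ is a union of subcomplexes $Y_i\subseteq U_i$.
Let $K_i$ be the $m_i$-skeleton of $Y_i$.
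By Lemma \ref{Lem:section}, $\xi_i$ has a nowhere zero section over $K_i$, so $w_{m_i}(\xi_i)$ vanishes on $K_i$.
The restriction $H^{m_i}(Y_i;\mathbb{Z}_2)\to H^{m_i}(K_i;\mathbb{Z}_2)$ is injective, so this class also vanishes on $Y_i$, and it therefore comes from $H^{m_i}(Y,Y_i;\mathbb{Z}_2)$.
The product of the classes then comes from $H^*(Y,Y_0\cup\cdots\cup Y_s;\mathbb{Z}_2)=0$, contrary to our assumption.
\end{proof}

Passing to skeleta is what makes $R(m)$ independent of the dimension of $Y$.
For oriented bundles, the same proof works with Euler classes.

\section{Application: Tverberg transversals in subspaces}
\label{Sec:application}

To apply Theorem \ref{Thm:bundles}, we lift the points one dimension higher, so that flats become linear subspaces.

\subspacethm*

\begin{proof}
Let $Y$ be the closed smooth manifold of all pairs $(h,W)$, where $h\in G_l(\R^d)$ and $W$ is an $m$-dimensional linear subspace of $h\oplus\R\subseteq\R^{d+1}$.
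Let $\xi$ be the bundle over $Y$ with fiber $W$, and let $\zeta$ be the bundle with fiber $h^\perp\subseteq\R^d$.
The number of assignments is $k+1+d-l=d-m+1$, and we first show that $w_m(\xi)^{d-m+1}\neq0$.

Project $e_{m+1},\ldots,e_{d+1}$ orthogonally to $W$, and project $e_{m+1},\ldots,e_l$ orthogonally to $h^\perp$.
This defines a section of $\xi^{\oplus(d-m+1)}\oplus\zeta^{\oplus k}$.
Its only zero is the pair in which $W$ is spanned by $e_1,\ldots,e_m$ and $h$ is spanned by $e_1,\ldots,e_l$.
Near this zero, $h$ is the graph of a linear map $(A_1,A_2)\colon\R^m\oplus\R^k\to\R^{d-l}$, and
\[ W=\{(v,\ Ev,\ A_1v+A_2Ev,\ Fv)\mid v\in\R^m\} \]
for linear maps $E\colon\R^m\to\R^k$ and $F\colon\R^m\to\R$.
In the coordinates $(A_1,A_2,E,F)$, the section agrees to first order with $(E^T,A_1^T,F^T,-A_2)$, so the zero is nondegenerate.
Hence the top Stiefel-Whitney class $w_m(\xi)^{d-m+1}w_{d-l}(\zeta)^k$ of this bundle is nonzero, and so is its first factor.

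Each map $p$ of a point assignment defines a section of $\xi$, whose value at $(h,W)$ is the orthogonal projection of $(p(h),1)$ to $W$.
By Theorem \ref{Thm:bundles}, there is a pair $(h,W)$ at which, for every $i$, the sections coming from $P_i$ have a Birch partition.
This means that the convex hull of each of the corresponding $r_i$ parts of $P_i^h$ meets
\[ g:=\{p\in h\mid(p,1)\perp W\}. \]
In particular, $g$ is nonempty.
The orthogonal complement of $W$ in $h\oplus\R$ has dimension $k+1$, so $g$ is a $k$-flat.
\end{proof}

This also proves Theorem \ref{Thm:main}.
Sadovek and Sober\'on \cite{ss} proved an analogue of Conjecture \ref{Conj:tv} for complex flats when all $r_i$ are powers of one prime, and they asked whether this condition can be dropped.
For large $r_i$ it can, at the cost of $2(d-k)$ points per set.

\begin{corollary}
Let $0\leq k<d$ and let $P_0,\ldots,P_k$ be sets in $\C^d$ with $|P_i|=(2d-2k+1)r_i$, where $r_i\geq R(2d-2k)$.
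Then there is a complex affine subspace of complex dimension $k$ that is an $r_i$-Tverberg transversal of $P_i$ for every $i$.
\end{corollary}

\begin{proof}
Let $\xi$ be the canonical bundle over the complex Grassmann manifold $G_{d-k}(\C^{d+1})$, viewed as a real bundle of rank $m=2d-2k$.
The projections of $k+1$ standard basis vectors have exactly one common zero, which is nondegenerate, so $w_m(\xi)^{k+1}\neq0$.
Apply Theorem \ref{Thm:bundles} to the projections of the vectors $(p,1)$, where $p\in P_i$.
For the resulting subspace $W$, the set $\{p\in\C^d\mid(p,1)\perp W\}$ is the required flat.
\end{proof}

Let us finish by explaining why our arguments stop $m$ points short of Conjecture \ref{Conj:tv}.
With fewer than $(m+1)r$ vectors, any partition into $r$ capturing sets has a part of size at most $m$, and such parts exist only in degenerate configurations.
Lemma \ref{Lem:rounding} produces parts of size $m+1$, and nothing in our construction steers the solution towards a degenerate configuration.
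Thus we do not decide whether the last $m$ points can be saved when the $r_i$ are large.
We have also made no attempt to optimize $R(m)$.

\end{document}
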